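# The classification of all graph, Exel–Laca and ultragraph C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the C\*-algebras of arbitrary countable graphs are classified up to stable isomorphism by ordered reduced filtered K-theory, and that every isomorphism of the invariant lifts. Adding a scale gives classification up to isomorphism. The same holds for Exel–Laca algebras and ultragraph algebras. This proves the Eilers–Restorff–Ruiz conjecture, without its hypothesis of finitely many ideals, and both Abrams–Tomforde conjectures. It also shows that homotopy equivalent algebras in these classes are isomorphic.

## 1. Introduction

All graphs, ultragraphs and matrices are countable. Tomforde [T1] introduced ultragraph algebras in order to treat graph algebras and Exel–Laca algebras together. By [KMST], all of these lie in the class $\mathcal G$ of C\*-algebras stably isomorphic to a graph C\*-algebra. We determine when two of them are isomorphic.

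### Previous results

Simple graph algebras are AF or purely infinite, so they are classified by the theorems of Elliott and Kirchberg–Phillips. Simple Cuntz–Krieger algebras had been classified by Rørdam [R1]. Beyond the AF case, the main K-theoretic results for non-simple algebras are these.

- Restorff [Re] classified Cuntz–Krieger algebras with finitely many ideals, using work of Boyle and Huang [BH].
- Eilers and Tomforde [ET] classified graph algebras with one nontrivial ideal.
- Eilers, Restorff and Ruiz conjectured in 2009 that ordered filtered K-theory classifies graph algebras with finitely many ideals up to stable isomorphism [ERR, Conjecture 1.1]. They verified many cases with at most four primitive ideals.
- Bentmann and Meyer [BM] classified purely infinite graph algebras with finitely many ideals, by a different invariant involving an obstruction class.
- Eilers, Restorff, Ruiz and Sørensen [ERRS1] classified all *unital* graph algebras and deduced the unital case of the Abrams–Tomforde conjectures [AT]. They left the non-unital case open, even for finitely many ideals, and expected it to need entirely different methods.

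We make no assumption on the unit, the ideal lattice, the K-groups or the real rank.

### The invariant

For $A\in\mathcal G$, let $\mathcal L(A)$ be the lattice of ideals $I$ such that $I\otimes\mathbb K$ is generated by projections. For a graph algebra these are the gauge-invariant ideals. Call $I\in\mathcal L(A)$ *irreducible* if there is a largest element $I^-\in\mathcal L(A)$ properly contained in $I$. The invariant $\mathrm{FK}_R^+(A)$ consists of:

1. the lattice $\mathcal L(A)$;
2. the groups $K_0(I)$ for $I\in\mathcal L(A)$, with their positive cones and the maps induced by inclusions;
3. for each irreducible $I$, the group $K_1(I/I^-)$ and the index map $\partial:K_1(I/I^-)\to K_0(I^-)$.

This adapts the reduced filtered K-theory of [Re, ERRS1] to infinite lattices. An *isomorphism* $\alpha$ of invariants is a lattice isomorphism $\theta$ together with isomorphisms of the corresponding groups that carry cones onto cones and commute with the listed maps.

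### Results

**Theorem A.** *Let $A,B\in\mathcal G$. Every isomorphism $\mathrm{FK}_R^+(A)\to \mathrm{FK}_R^+(B)$ is induced by an isomorphism $A\otimes\mathbb K\to B\otimes\mathbb K$.*

An isomorphism $\alpha$ induces an isomorphism $V(A)\to V(B)$ of Murray–von Neumann monoids (Lemma 2.1). Suppose $A$ has an increasing approximate unit of projections $0=e_0\le e_1\le\cdots$. Every graph, Exel–Laca or ultragraph algebra has one [T1, proof of Lemma 3.2]. The *scale* of $A$ is the sequence $([e_n-e_{n-1}])_n$ in $V(A)$, modulo the equivalence relation generated by summing consecutive terms in finite blocks. It does not depend on $(e_n)$ (Lemma 7.1). For unital $A$ it just records $[1_A]$.

**Theorem B.** *Let $A,B\in\mathcal G$ have approximate units of projections. An isomorphism $\mathrm{FK}_R^+(A)\to \mathrm{FK}_R^+(B)$ is induced by an isomorphism $A\to B$ if and only if it preserves the scale.*

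**Corollary C.**

1. *The Eilers–Restorff–Ruiz conjecture is true.*
2. *Homotopy equivalent graph, Exel–Laca or ultragraph C\*-algebras are isomorphic.*
3. *The Abrams–Tomforde conjectures hold for all countable graphs $E,F$. If the Leavitt path algebras $L_{\mathbb C}(E)$ and $L_{\mathbb C}(F)$ are isomorphic as rings, then $C^*(E)\cong C^*(F)$. If they are Morita equivalent, then $C^*(E)$ and $C^*(F)$ are stably isomorphic.*

### Method

Section 3 lifts $\alpha$ to a filtered chain homotopy equivalence of two-term complexes. For finite lattices such complexes appear in [BH, BM]. Section 4 supplies the non-stable K-theory needed to realize chain maps by \*-homomorphisms. Section 5 proves a uniqueness theorem by solving a cocycle equation one strongly connected component at a time. For components that are not cycles we adapt Rørdam's Rohlin-tower argument [R1] to non-unital endomorphisms. For cycles we use Berg's technique [Be] and a cyclic permutation. Elliott's intertwining argument finishes the proof.

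## 2. Preliminaries

Call a graph *regular* if every vertex emits a finite, nonzero number of edges. By desingularization [DT] and the addition of heads [T2], for each $A\in\mathcal G$ there is a regular graph $E$ with $A\otimes\mathbb K\cong C^*(E)$. Until Section 7, $E$ and $F$ are regular, $A=C^*(E)$ and $B=C^*(F)$. The defining relations are
$$s_e^*s_e=p_{r(e)},\qquad p_v=\sum_{s(e)=v}s_es_e^*.$$
We write $U_0(D)$ for the identity component of the unitary group of $D$.

The symbols $\mathbb Z^S$ and $\mathbb N^S$ denote *finitely supported* vectors. On $\mathbb Z^{E^0}$ put
$$Mv=\sum_{s(e)=v}r(e),\qquad d=1-M.$$
For $a\in\mathbb N^{E^0}$ let $p_a=\bigoplus_v p_v^{\oplus a_v}$. The letter $H$ always denotes a hereditary saturated set of vertices, and $I_H$ is the ideal it generates. We write $H_a$ for the smallest such set containing $\operatorname{supp}a$. Directed joins of hereditary saturated sets are unions, so $H_a$ is a compact element of their lattice.

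Mutual reachability divides $E^0$ into *classes*. We order them so that paths go downwards. A *component* is a class containing a cycle. It is *cyclic* if its induced graph is a single cycle, and *noncyclic* otherwise.

We use the following standard results.

**(G1)** [BPRS, AMP] The map $H\mapsto I_H$ is a lattice isomorphism onto $\mathcal L(A)$. For $H'\subsetneq H$, the algebra $I_H/I_{H'}$ is Morita equivalent to the algebra of the graph on $H\setminus H'$. If nothing lies strictly between $H'$ and $H$, it is AF, Morita equivalent to $C(\mathbb T)$, or purely infinite simple, according as $H\setminus H'$ contains no component, a cyclic one, or a noncyclic one.

**(G2)** [CET] The groups $K_0(I_H/I_{H'})$ and $K_1(I_H/I_{H'})$ are the cokernel and kernel of $d$ on $\mathbb Z^H/\mathbb Z^{H'}$. The six-term sequences are given by the snake lemma. In particular, $K_1(I_H)\to K_1(A)$ is injective.

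**(G3)** [AMP] Every projection over $A$ is equivalent to some $p_a$, and $V(A)$ is separative. Hence projections that generate the same ideal $I$ and have the same class in $K_0(I)$ are equivalent.

Thus $K_0(H):=K_0(I_H)=\mathbb Z^H/d\mathbb Z^H$, and its positive cone is the image of $\mathbb N^H$. The trichotomy in (G1) and the injectivity in (G2) also hold for finite graphs with sinks.

We also need three elementary facts.

**(E1)** A vertex of $H_a$ that lies on a cycle is reachable from $\operatorname{supp}a$. Indeed, saturating a hereditary set adds no vertex on a cycle.

**(E2)** If $dz=0$, every class that is maximal among those meeting $\operatorname{supp}z$ is a component. Indeed, a maximal vertex $v$ on no cycle has $(dz)_v=z_v$.

**(E3)** Let $v$ lie in a component $C$ and let $w$ be reachable from $v$. If $w\notin C$, or if $C$ is noncyclic, then $p_v\oplus p_w\precsim p_v$. Indeed, there are a closed path at $v$ and a path from $v$ to $w$, neither extending the other.

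For a component $C$, put $H_C=H_v$ for any $v\in C$. This set is irreducible, and $H_C^-$ consists of its vertices that do not reach $C$. By (E1), and (E2) in the quotient graph,
$$K_1(C):=K_1(I_{H_C}/I_{H_C^-})=\{z\in\mathbb Z^C: dz\in\mathbb Z^{H_C^-}\},\qquad \partial z=[dz].$$
The quotient $\mathbb Z^C/K_1(C)$ embeds in $\mathbb Z^C$. So $K_1(C)$ is a free direct summand of $\mathbb Z^C$. If an irreducible $H$ is not of the form $H_C$, then $I_H/I_{H^-}$ is AF and has trivial $K_1$.

From now on, fix an isomorphism $\alpha:\mathrm{FK}_R^+(A)\to\mathrm{FK}_R^+(B)$ with lattice map $\theta$.

**Lemma 2.1.** *There is a bijection $C\mapsto C'$ between the components of $E$ and $F$, preserving cyclicity, with $\theta H_C=H_{C'}$. For each $a\in\mathbb N^{E^0}$ there is $b\in\mathbb N^{F^0}$ with $H_b=\theta H_a$ and $[b]=\alpha[a]$ in $K_0(\theta H_a)$. The rule $[p_a]\mapsto[p_b]$ is an isomorphism $V(A)\to V(B)$.*

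*Proof.* For irreducible $H$, the invariant determines $K_0(I_H/I_{H^-})$ and its cone, as a quotient of $K_0(H)$. The cone is the whole group exactly in the noncyclic case. The cyclic and AF cases are distinguished by $K_1$. This proves the first claim.

Put $H=H_a$ and choose $b_0\in\mathbb N^{\theta H}$ representing $\alpha[a]$. Define $H_1\subseteq H$ by letting $\theta H_1$ be the join of $H_{b_0}$ and all $H_{C'}$ with $C'\subseteq\theta H$ noncyclic.

Suppose $H_1\ne H$. By compactness, $H_1$ lies in a maximal $H_2\subsetneq H$. The set $H\setminus H_2$ contains no noncyclic component. By (G1), the nonzero image of $p_a$ in $I_H/I_{H_2}$ therefore has nonzero $K_0$-class. But $[a]$ comes from $K_0(H_1)$, a contradiction.

So $H_1=H$, and by compactness finitely many $C'$ suffice in the join. For each of them choose $v\in C'$. By (E3), $p_v\sim p_v\oplus p_n$ for some $n\in\mathbb N^{H_{C'}}$ with $n_v\geq1$. Then $[n]=0$ and $H_n=H_{C'}$. Adding these vectors to $b_0$ gives $b$. The last claim follows from (G3) and the same argument for $\alpha^{-1}$. ∎

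## 3. Lifting the invariant to a chain homotopy equivalence

Put $P=\mathbb Z^{E^0}$ and $Q=\mathbb Z^{F^0}$, with subgroups $P(H)=\mathbb Z^H$ and $Q(H)=\mathbb Z^{\theta H}$. A homomorphism is *filtered* if it respects these subgroups for every $H$. It suffices to check this on each vertex $v$, with $H=H_v$.

A *chain map* $f=(f_0,f_1)$ is a pair of filtered maps $P\to Q$ with $df_1=f_0d$. Two chain maps are *homotopic* if they differ by $(dh,hd)$ with $h$ filtered. We say that $f$ *induces $\alpha$* if $f_0$ induces $\alpha$ on every $K_0(H)$, and
$$f_1z\equiv\alpha z \pmod{Q(H_C^-)}\qquad(z\in K_1(C))$$
for every component $C$. This property is invariant under homotopy.

**Lemma 3.1.** *Some chain map induces $\alpha$.*

*Proof.* Choose $f_0v\in Q(H_v)$ representing $\alpha[v]\in K_0(\theta H_v)$. By naturality, $f_0$ induces $\alpha$ on every $K_0(H)$. Since $[dv]=0$ in $K_0(H_v)$, we can choose $f_1v\in Q(H_v)$ with $df_1v=f_0dv$.

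For each component $C$, the map $f_1$ induces $f_C:K_1(C)\to K_1(C')$, and $\partial f_C=\alpha\partial=\partial\alpha$. Thus each value of $\alpha-f_C$ lifts to $\ker d\cap Q(H_C)$. As $K_1(C)$ is a free summand of $\mathbb Z^C$, there is a homomorphism $\mathbb Z^C\to\ker d\cap Q(H_C)$ whose restriction lifts $\alpha-f_C$. Add it to $f_1$ on $\mathbb Z^C$, for every $C$. ∎

When there are infinite descending chains of components, a chain map inducing $\alpha$ need not be an equivalence. A back-and-forth argument repairs this.

**Proposition 3.2.** *There are mutually homotopy inverse chain maps $f$ and $g$ inducing $\alpha$ and $\alpha^{-1}$.*

*Proof.* Choose $f$ and $g$ by Lemma 3.1. We keep $f_0,g_0$ fixed and vary $f_1,g_1$. As in Schanuel's lemma, pass to $R=P\oplus Q$, filtered by $R(H)=P(H)\oplus Q(H)$. Define
$$\sigma(x,y)=(dx-g_0y,\;y),\qquad \tau(x,y)=(x,\;dy-f_0x).$$
The filtered endomorphisms $\Phi,\Psi$ of $R$ with $\tau\Phi=\sigma$ and $\sigma\Psi=\tau$ are exactly those of the form
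$$\Phi(x,y)=(dx-g_0y,\;f_1x-h'y),\qquad \Psi(x,y)=(g_1y-hx,\;dy-f_0x),$$
where $(f_0,f_1)$ and $(g_0,g_1)$ are chain maps and $h,h'$ are filtered with $dh=g_0f_0-1$ and $dh'=f_0g_0-1$.

Call $\Phi$ *admissible* if $(f_0,f_1)$ induces $\alpha$, and call $\Psi$ admissible if $(g_0,g_1)$ induces $\alpha^{-1}$. Admissible maps exist, since $h$ and $h'$ can be chosen vertex by vertex. We have
$$\Psi\Phi(x,0)=(g_1f_1x-hdx,\,0),\qquad \Phi\Psi(0,y)=(0,\,f_1g_1y-h'dy).\tag{3.1}$$
So it suffices to find mutually inverse admissible maps.

*Claim. Given an admissible $\Phi$ and a finite set $S\subset R$, there is an admissible $\Psi'$ with $\Psi'\Phi=1$ on $S$.*

Choose a basis of $R$ consisting of the vertices of $F$, the vertices of $E$ on no cycle, and, for each component $C$ of $E$, a basis of $\mathbb Z^C$ containing a basis of $K_1(C)$. Each $R(H)$ is spanned by part of this basis. Hence coordinate projections are filtered.

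Partially order the basis as follows. Vertices of $F$ lie above all basis elements of $P$. Basis elements of $P$ belonging to different classes are ordered as their classes are. Within $\mathbb Z^C$, basis elements outside $K_1(C)$ lie above those inside it.

Take any admissible $\Psi$ and put $k=\Psi\Phi-1$. Then $\sigma k=0$, so $k$ takes values in $\ker d\oplus0$. It sends each basis element $b$ to a combination of strictly lower ones:

- For vertices of $F$ this is clear.
- Let $b$ be a vertex of $E$ on no cycle. By (E1) and (E2), each vertex in the support of $kb$ is reachable from $b$ through a component. It is therefore strictly below $b$.
- Let $b\in\mathbb Z^C$. In the same way, $kb$ is supported on $C$ and classes below $C$, and its $C$-part lies in $K_1(C)$. If $b\in K_1(C)$, that part vanishes by (3.1) and admissibility, since $db\in P(H_C^-)$.

Let $\pi$ be a finite-rank coordinate projection whose range contains $S$. Then $\pi k\pi$ is nilpotent. Put
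$$m=k(1+\pi k\pi)^{-1}\pi,\qquad \Psi'=(1-m)\Psi .$$
The map $m$ is filtered and $\sigma m=0$, so $\sigma\Psi'=\tau$. Also $m(1+k)\pi=k\pi$, so $\Psi'\Phi\pi=\pi$.

Finally, $m$ strictly lowers the order, so it maps $K_1(C)\oplus 0$ into $R(H_C^-)$. For $y\in K_1(C')$ we have $\Psi(0,y)\equiv(\alpha^{-1}y,0)$ modulo $R(H_C^-)$. The same therefore holds for $\Psi'$, which is thus admissible. This proves the claim.

The claim also holds with the roles of $E$ and $F$ exchanged. Use it alternately to find admissible $\Phi_n,\Psi_n$ and increasing finite sets $S_n,T_n$, each sequence exhausting $R$, such that
$$\Psi_n\Phi_n=1\text{ on }S_n,\qquad \Phi_nS_n\subseteq T_n,$$
$$\Phi_{n+1}\Psi_n=1\text{ on }T_n,\qquad \Psi_nT_n\subseteq S_{n+1}.$$
Then $\Phi_{n+1}=\Phi_n$ on $S_n$ and $\Psi_{n+1}=\Psi_n$ on $T_n$. Both sequences are eventually constant at each point. Their limits are admissible and mutually inverse. ∎

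## 4. Non-stable K-theory

A *unitary* $x:p\to q$ between projections over $A$ is a matrix with $x^*x=p$ and $xx^*=q$. The Cuntz–Krieger relations say that the column
$$c_v=(s_e^*)_{s(e)=v}:p_v\to p_{Mv}$$
is a unitary. For $a\in\mathbb N^{E^0}$ put $c_a=\bigoplus_v c_v^{\oplus a_v}$. For $z=z^+-z^-\in\mathbb Z^{E^0}$ put $c_z=c_{z^+}\oplus c_{z^-}^*$.

Let $E^*v$ be the set of paths ending at $v$, and consider the Toeplitz extension
$$0\to\bigoplus_v\mathbb K(\ell^2(E^*v))\to\mathcal T(E)\to A\to0.$$
By [Pi], $K_1(\mathcal T(E))=0$, the group $K_0(\mathcal T(E))$ is free on the vertex projections, and the inclusion of the ideal induces $d$.

Lift a unitary $x:p_a\to p_b$ to a matrix $\tilde x=p_b\tilde xp_a$ over $\mathcal T(E)$. In the representation on $\ell^2(E^*v)$, it is a Fredholm operator from the range of $p_a$ to that of $p_b$. It is invertible for all but finitely many $v$. Its Fredholm indices form a vector $\operatorname{ind}x\in\mathbb Z^{E^0}$. The following properties come directly from the definition and the six-term sequence.

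- **(I1)** The index is homotopy invariant and additive under composition and direct sums. Permutations of summands have index $0$, and we suppress them. Also $\operatorname{ind}c_z=z$.
- **(I2)** $d(\operatorname{ind}x)=a-b$.
- **(I3)** The image of $x$ over $A/I_H$ has index $(\operatorname{ind}x)|_{E^0\setminus H}$. In particular, $\operatorname{ind}x\in\mathbb Z^H$ when $a,b\in\mathbb N^H$.
- **(I4)** For $a=b$, the index gives an isomorphism $K_1(A)\to\ker d$.

We use the index to make the identifications in (G2). Thus $z\in K_1(C)$ is represented by $c_z$ modulo $I_{H_C^-}$, whose boundary is $[dz]$.

**Lemma 4.1.** *Let $p\in M_n(A)$ be a projection. A unitary $y$ of $pM_n(A)p$ with trivial class in $K_1(A)$ lies in $U_0(pM_n(A)p)$.*

*Proof.* We may take $p=p_a$. The algebra $A$ is the inductive limit of the algebras of its finite subgraphs in which each vertex emits all or none of its edges. So we may assume that $E$ is finite, allowing sinks.

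Choose a maximal chain $0=I_0\subset\dots\subset I_m$ of gauge-invariant ideals ending at the ideal generated by $p$. Put $D_j=pM_n(I_j)p$. This is a full hereditary subalgebra of $M_n(I_j)$, so $K_1(D_j)\to K_1(A)$ is injective. Each $D_j/D_{j-1}$ has stable rank one or is purely infinite simple. Hence $K_1$-trivial unitaries in its unitization are null-homotopic [Ri, Cu].

Suppose $y\in p+D_j$. Then $[y]=0$ in $K_1(D_j)$, so $y$ is null-homotopic modulo $D_{j-1}$. Lifting the homotopy moves $y$ into $p+D_{j-1}$. Descending from $j=m$ proves the lemma. ∎

**Lemma 4.2.** *Suppose $H_a=H_b=H$, $z\in\mathbb Z^H$ and $dz=a-b$. Then there is a unitary $p_a\to p_b$ of index $z$.*

*Proof.* By (G3) there is some unitary $p_a\to p_b$. By (I1)–(I3) we may therefore assume that $a=b$ and $dz=0$.

Let $C_1,\dots,C_k$ be the maximal classes meeting $\operatorname{supp}z$. They are components by (E2). Choose $v_i\in C_i$ and, by (E1), paths from $\operatorname{supp}a$ to the $v_i$. None of these paths extends another, because the $C_i$ are incomparable. Hence $\bigoplus_i p_{v_i}\precsim p_a$.

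Let $T$ be the set of vertices that are reachable from some $v_i$ and lie in no cyclic $C_i$. It is hereditary. If $C_i$ is cyclic, then $dz=0$ forces $z$ to have a constant value $m_i$ on $C_i$. Apply the unitaries $c_w$ successively at the vertices $w$ of this cycle, going round $|m_i|$ times. This gives a unitary $p_{v_i}\to p_{v_i+t_i}$ of index $|m_i|1_{C_i}$, with $t_i\in\mathbb N^T$. Replace it by its adjoint if $m_i<0$.

Take the direct sum of these unitaries, the projections $p_{v_i}$ for noncyclic $C_i$, and $c_{z|_T}$. It has index $z$. By (I2) it is a unitary from some $p_c$ to itself, where $c\in\sum_i v_i+\mathbb N^T$. By (E3), $p_c\precsim\bigoplus_i p_{v_i}\precsim p_a$. Transport the unitary to a subprojection of $p_a$ and add the complementary projection. This does not change its $K_1$-class. ∎

Now let $\varphi:A\to B$ be a \*-homomorphism, and suppose we are given vectors $f_0v\in\mathbb N^{F^0}$ and unitaries $\xi_v:\varphi(p_v)\to p_{f_0v}$. Define $\xi_a$ by direct sums. For a unitary $x:p_a\to p_b$ put $x^\varphi=\xi_b\varphi(x)\xi_a^*$.

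**Lemma 4.3.** *Define $f_1:P\to Q$ by $f_1v=\operatorname{ind}c_v^\varphi$. Then $\operatorname{ind}x^\varphi=f_1(\operatorname{ind}x)$ for every unitary $x:p_a\to p_b$.*

*Proof.* Let $z=\operatorname{ind}x$ and $y=x\oplus c_z^*$. Then $y$ has index zero. By (I2) and (I4), it is a $K_1$-trivial unitary from a projection to itself. So is $y^\varphi$. Hence $0=\operatorname{ind}y^\varphi=\operatorname{ind}x^\varphi-f_1z$. ∎

For $v$ in a component $C$, put $J_v=p_vI_{H_C^-}p_v$. This is the closed span of the $s_\mu s_\nu^*$ with $\mu,\nu$ starting at $v$ and ending outside $C$. The projections
$$q_n=\sum\{s_\mu s_\mu^*: s(\mu)=v,\ |\mu|=n,\ r(\mu)\notin C\}$$
form an increasing approximate unit for $J_v$. Also $p_vAp_v/J_v=p_vC^*(C)p_v$.

**Lemma 4.4.** *Let $v$ lie in a component $C$.*

*(a) Every $u\in U_0(p_vAp_v)\cap(p_v+J_v)$ is a limit of unitaries $y+p_v-q_n$ with $y\in U_0(q_nAq_n)$.*

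*(b) If $C$ is noncyclic, every element of $U_0(p_vAp_v)$ is joined to $p_v$ by a path of unitaries of length at most $8\pi$.*

*Proof.* (a) For large $n$, let $y$ be the unitary part of $q_nuq_n$. It is trivial in $K_1(A)$, so Lemma 4.1 applies.

(b) The quotient $p_vAp_v/J_v$ is purely infinite simple. So its unitaries of finite spectrum are dense in $U_0$ [Ph]. Each element of $U_0$ of the quotient is thus a product $e^{ih_1}e^{ih_2}$ with $\|h_i\|\le\pi$. Lift the $h_i$ and use (a). A path of length at most $3\pi$ then brings the given unitary to the form $y+p_v-q_n$.

Choose unitaries $y=y_0,\dots,y_k=q_n$ of $q_nAq_n$ with consecutive distances less than $1$. The projection $p_v-q_n$ dominates $s_\mu s_\mu^*$ for a path $\mu$ in $C$. By (E3) it dominates $2k$ orthogonal copies of $q_n$. So we may work in $M_{2k+1}(q_nAq_n)$ and use a standard trick.

A matrix $\operatorname{diag}(x,x^*)$ is a product of two self-adjoint unitaries. Hence a path of length at most $2\pi$ joins $y\oplus1$ to $\operatorname{diag}(y_0,y_1^*,y_1,\dots,y_k^*,y_k)$. This is within distance $1$ of $\operatorname{diag}(y_0,y_0^*,\dots,y_{k-1},y_{k-1}^*,1)$, which is joined to $1$ by a path of length at most $2\pi$. ∎

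## 5. The uniqueness theorem

In each cyclic component, fix a *base vertex* $v$ and let $\gamma$ be the cycle based at $v$. Then $p_vAp_v/J_v\cong C(\mathbb T)$, with $s_\gamma$ as the coordinate function.

**Theorem 5.1.** *Let $u_v\in U_0(p_vAp_v)$ for $v\in E^0$. Let $\rho$ be the endomorphism of $A$ with $\rho(p_v)=p_v$ and $\rho(s_e)=u_{s(e)}s_e$. Suppose that $\rho(s_\gamma)-s_\gamma\in J_v$ for the base vertex and cycle of every cyclic component. Then $\rho$ is approximately unitarily equivalent to the identity.*

We first solve a cocycle equation in two situations. Let $\lambda$ be a possibly non-unital \*-endomorphism of a unital C\*-algebra $D$. Then
$$\Lambda(w)=\lambda(w)+1-\lambda(1)$$
is a contractive group endomorphism of $U_0(D)$. An *$\varepsilon$-solution* for $u\in U_0(D)$ is an element $w\in U_0(D)$ with $\|w-u\Lambda(w)\|<\varepsilon$.

Put $u^{(k)}=u\Lambda(u)\cdots\Lambda^{k-1}(u)$. Since $u\Lambda(u^{(k)})=u^{(k)}\Lambda^k(u)$, we have:
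$$\text{if $w$ is an $\varepsilon$-solution for $\Lambda^k(u)$, then $u^{(k)}w$ is one for $u$.}\tag{5.1}$$

### Noncyclic components

Let $G$ be a finite strongly connected graph that is not a cycle. Let $\mathcal F_k$ be the finite-dimensional algebra with matrix units $e_{\mu\nu}$, indexed by pairs of paths of length $k$ with the same source and the same range. Write $y\otimes1$ and $1\otimes y$ for the unital embeddings into $\mathcal F_{k+1}$ given by appending and by prepending an edge. Extending in both directions gives the bilateral AF algebra of $G$, with its shift automorphism.

Holton [Ho] proved that this shift has the Rohlin property when $G$ is aperiodic. We need only the following consequence.

**(R)** *For every $n$ there are $N_1,\dots,N_t\ge n$ with the following property. For every $\varepsilon>0$, some $\mathcal F_k$ contains projections $e_{ij}$ $(1\le i\le t,\ 1\le j\le N_i)$ with sum $1$ and*
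$$\sum_i\sum_{j<N_i}\|1\otimes e_{ij}-e_{i,j+1}\otimes1\|<\varepsilon .$$

Statement (R) also holds when $G$ has period $p>1$. In that case the bilateral algebra is a direct sum of $p$ summands permuted cyclically by the shift. On one summand, the $p$-th power of the shift is the shift of an aperiodic graph, whose edges are the paths of length $p$ starting in one periodic class. Its towers of height $N$, together with their translates, give towers of height $pN$.

**Lemma 5.2.** *Let $G$ be a finite strongly connected subgraph of $E$ that is not a cycle. Put $D=\bigoplus_{v\in G^0}p_vAp_v$ and $\lambda(x)=\sum_{e\in G^1}s_exs_e^*$. Then every $u\in U_0(D)$ has $\varepsilon$-solutions for all $\varepsilon>0$.*

*Proof.* Take towers as in (R) with $(N_i-1)\varepsilon>8\pi$. Let $m=\max_iN_i$ and $a=\Lambda^m(u)$. By Lemma 4.4(b), there are $z_{ij}\in U_0(D)$ with
$$z_{i1}=1,\qquad z_{iN_i}=\Lambda^{m-N_i}(u^{(N_i)})^*,\qquad\|z_{ij}-z_{i,j+1}\|<\varepsilon .$$
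Put $x_{ij}=a^{(j)}\Lambda^j(z_{ij})$ and $x_{i0}=1$. Then
$$x_{iN_i}=1,\qquad \|a\Lambda(x_{i,j-1})-x_{ij}\|<\varepsilon\quad(1\le j\le N_i).\tag{5.2}$$

Define $\pi_k:\mathcal F_k\to D$ by $\pi_k(e_{\mu\nu})=s_\mu s_\nu^*$. Its range commutes with $\lambda^k(D)$, and
$$\pi_k(1)=\lambda^k(1),\qquad \lambda\pi_k(y)=\pi_{k+1}(1\otimes y),\qquad \pi_k(y)\lambda^{k+1}(1)=\pi_{k+1}(y\otimes1).$$
For a family $(y_{ij})$ in $U_0(D)$, set
$$\langle y_{ij}\rangle=\sum_{i,j}\pi_k(e_{ij})\lambda^k(y_{ij})+1-\lambda^k(1).$$
This is a group homomorphism into $U_0(D)$, contractive for the maximum norm. It sends the constant family $a$ to $\Lambda^k(a)$. Put $w=\langle x_{ij}\rangle$. Then
$$\Lambda(w)=\sum_{i,j}\pi_{k+1}(1\otimes e_{ij})\lambda^{k+1}(x_{ij})+1-\lambda^{k+1}(1),$$
$$\langle\Lambda(x_{i,j-1})\rangle=\sum_{i,j}\pi_{k+1}(e_{ij}\otimes1)\lambda^{k+1}(x_{i,j-1})+1-\lambda^{k+1}(1).$$

Compare the terms with $j<N_i$ in the first sum to those with $j>1$ in the second. By (R) their totals differ by less than $\varepsilon$. The remaining terms have $x_{iN_i}=x_{i0}=1$. Their totals also differ by less than $\varepsilon$, because both families of projections sum to $1$.

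By (5.2), $\|\Lambda^k(a)\Lambda(w)-w\|<3\varepsilon$. Since $\Lambda^k(a)=\Lambda^{k+m}(u)$, statement (5.1) gives a $3\varepsilon$-solution for $u$. ∎

### Cyclic components

**Lemma 5.3.** *Let $s$ be an isometry in a unital C\*-algebra $D$, and let $\lambda(x)=sxs^*$. Put $q=1-s^ms^{*m}$ and let $u=y+1-q$ with $y\in U_0(qDq)$. Then $u$ has $\varepsilon$-solutions for all $\varepsilon>0$.*

*Proof.* If $s$ is unitary, then $u=1$ and we take $w=1$. Otherwise put $D_0=(1-ss^*)D(1-ss^*)$. Let $U$ be the bilateral shift on the Hilbert module $X=\ell^2(\mathbb Z,D_0)$. Let $\Gamma$ be the group of unitaries $w'\oplus1$ on $X$, where $w'\in U_0(M_I(D_0))$ for some finite interval $I$.

The map $e_{ij}\otimes x\mapsto s^ixs^{*j}$, extended unitally, takes the elements of $\Gamma$ with $I\subset[0,\infty)$ into $U_0(D)$. It carries $\operatorname{Ad}U$ to $\Lambda$. We regard $u$ as an element of $\Gamma$ with $I=[0,m]$. It suffices to find $w\in\Gamma$ with $\|w-uUwU^*\|$ small. Indeed, translating $u$ and $w$ far to the right then gives a solution for some $\Lambda^k(u)$, and (5.1) applies.

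*Step 1: an almost invariant block containing $u$.* Choose $L>\pi/\varepsilon$ and put $N=m+L$. Define $g:\mathbb Z\to[0,1]$ by $g=1$ on $[0,m]$, by
$$g(m+j)=\cos\frac{\pi j}{2L},\qquad g(-L+j)=\sin\frac{\pi j}{2L}\qquad(0\le j\le L),$$
and by $g=0$ elsewhere. Identify $D_0^N$ with $\ell^2(\mathbb Z/N,D_0)$, and let $Z$ be its cyclic shift. The formula $(V_0\xi)(i)=g(i)\xi(i\bmod N)$ defines an isometry $V_0:D_0^N\to X$ with
$$\|UV_0-V_0Z\|\le\pi/L<\varepsilon.$$
Moreover, $u=1+V_0(\bar u-1)V_0^*$ for some $\bar u\in U_0(M_N(D_0))$.

*Step 2: $U$ almost contains every unitary $x\in M_N(D_0)$.* Choose $N$ disjoint intervals $[t_a,t_a+T-1]$, indexed by the coordinates $a$ of $D_0^N$. Set
$$(W\xi)(t_a+j)=T^{-1/2}(x^{-j}\xi)_a\qquad(0\le j<T),$$
with all other coordinates zero. Then $W:D_0^N\to X$ is an isometry. Only the endpoints of the intervals contribute to $UW-Wx$, so $\|UW-Wx\|\le2T^{-1/2}$. The intervals can be placed as far out as we wish.

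*Step 3: permuting the blocks.* Choose unitaries $Z=y_0,y_1,\dots,y_n=\bar uZ$ with consecutive distances less than $\varepsilon$. Put $Y=y_0\oplus\dots\oplus y_n$. Apply Step 2 to $y_1,\dots,y_n$, with disjoint supports away from that of $V_0$. This extends $V_0$ to a finitely supported isometry
$$V=(V_0,\dots,V_n):(D_0^N)^{n+1}\to X,\qquad \|UV-VY\|<2\varepsilon.$$

Let $\sigma$ be the cyclic permutation matrix with $\sigma Y\sigma^*=y_n\oplus y_0\oplus\dots\oplus y_{n-1}$. This is within $\varepsilon$ of $(\bar u\oplus1)Y=y_n\oplus y_1\oplus\dots\oplus y_n$. Therefore
$$\|\sigma-(\bar u\oplus1)Y\sigma Y^*\|<\varepsilon.$$
Put $w=1+V(\sigma-1)V^*$. It lies in $\Gamma$ because $\sigma$ is a scalar unitary matrix. The unitary $uUwU^*$ is within $8\varepsilon$ of
$$1+V\big((\bar u\oplus1)Y\sigma Y^*-1\big)V^*,$$
and hence within $9\varepsilon$ of $w$. ∎

### Proof of Theorem 5.1

Fix $\varepsilon>0$ and a finite set $S\subset E^0$. Enlarge $S$ inside the components that it meets, so that it contains each such cyclic component, and meets each such noncyclic component in a finite strongly connected graph that is not a cycle.

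Put $w_v=p_v$ for $v\notin S$. We shall find $w_v\in U_0(p_vAp_v)$ for $v\in S$ such that
$$\Big\|w_v-u_v\sum_{s(e)=v}s_ew_{r(e)}s_e^*\Big\|<\varepsilon\qquad(v\in S).\tag{5.3}$$
Then the unitary $W=1+\sum_{v\in S}(w_v-p_v)$ satisfies $\|Ws_eW^*-\rho(s_e)\|<\varepsilon$ whenever $s(e)\in S$. This proves the theorem.

We treat the finitely many classes meeting $S$ from the bottom up. For a vertex on no cycle, define $w_v$ so that the difference in (5.3) is zero.

Now let $C$ be a component, and let $G$ be the graph induced on $S\cap C$. Define $D$ and $\lambda$ by the formulas in Lemma 5.2. The unitaries $w_{r(e)}$ are already chosen for all edges leaving $G$. Put
$$\tilde u=\Big(\sum_{v\in G^0}u_v\Big)\Big(\lambda(1)+\sum_{s(e)\in G^0,\ r(e)\notin G^0}s_ew_{r(e)}s_e^*\Big)\in U_0(D).$$
The inequalities (5.3) for $v\in G^0$ say exactly that $(w_v)_{v\in G^0}$ is an $\varepsilon$-solution for $\tilde u$. If $C$ is noncyclic, Lemma 5.2 provides one.

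Suppose $C$ is cyclic, with base vertex $v$ and cycle $\gamma$ of length $n$. Given $w_v$, go backwards round the cycle and solve the equations at the other vertices exactly. The remaining inequality is
$$\big\|w_v-\hat u\,(s_\gamma w_vs_\gamma^*+p_v-s_\gamma s_\gamma^*)\big\|<\varepsilon,\qquad \hat u=p_v\tilde u^{(n)}\in U_0(p_vAp_v).$$
For $e\in G^1$ we have $\tilde us_e=\rho(s_e)$ and $\Lambda(x)s_e=s_ex$. Hence $\hat us_\gamma=\rho(s_\gamma)$. As $s_\gamma$ is unitary modulo $J_v$, the hypothesis gives $\hat u\in p_v+J_v$.

Now $q_{mn}=p_v-s_\gamma^ms_\gamma^{*m}$. So by Lemma 4.4(a), $\hat u$ is a limit of unitaries to which Lemma 5.3 applies with $s=s_\gamma$. This provides $w_v$. ∎

## 6. Proof of Theorem A

We may assume that $A=C^*(E)$ and $B=C^*(F)$ are stable. Take $f$ and $g$ from Proposition 3.2. Changing each $f_0v$ by an element of $dQ(H_v)$ is achieved by a homotopy. So by Lemma 2.1 we may assume that
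$$f_0v\in\mathbb N^{F^0},\qquad H_{f_0v}=\theta H_v,$$
and likewise for $g$.

**Construction of homomorphisms.** We have $H_{Mv}=H_v$, and $\theta$ preserves joins. Hence $H_{f_0Mv}=\theta H_v$. Also $df_1v=f_0v-f_0Mv$. Lemma 4.2 therefore gives unitaries $x_v:p_{f_0v}\to p_{f_0Mv}$ of index $f_1v$.

Since $B$ is stable, it contains mutually orthogonal projections $P_v$ with unitaries $\xi_v:P_v\to p_{f_0v}$. By the universal property of $A$, the formulas
$$\varphi(p_v)=P_v,\qquad\varphi(c_v)=\xi_{Mv}^*x_v\xi_v$$
define a \*-homomorphism $\varphi:A\to B$. The image $\varphi(I_H)$ generates $I_{\theta H}$, and $\varphi$ induces $\alpha$ on each $K_0(H)$. It also induces $\alpha$ on each $K_1(C)$, by (I3) and the equality $\operatorname{ind}c_z^\varphi=f_1z$. Construct $\psi:B\to A$ from $g$ in the same way, with unitaries $\xi'_w$.

**Normalization on circles.** Let $C$ be a cyclic component with base vertex $v$ and cycle $\gamma$. Let $v',\gamma'$ be those of $C'$, and put $\bar B=I_{H_{C'}}/I_{H_{C'}^-}$.

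The map $\varphi$ induces an order isomorphism on $K_0$ of these subquotients, and $V(\bar B)=\mathbb N$. So there is a unitary $t:\varphi(p_v)\to p_{v'}$ in $\bar B$. Since $\varphi$ also induces an isomorphism on $K_1$, the unitary $t\varphi(s_\gamma)t^*\in p_{v'}\bar Bp_{v'}=C(\mathbb T)$ has winding number $\pm1$.

Lifting a logarithm gives a self-adjoint $b\in\varphi(p_v)B\varphi(p_v)$ with $te^{ib}\varphi(s_\gamma)t^*=s_{\gamma'}^{\pm1}$ in $\bar B$. Replace $\varphi(s_e)$ by $e^{ib}\varphi(s_e)$ for all edges with $s(e)=v$. This changes no index and does not affect the other cyclic components. We may therefore assume that
$$t\varphi(s_\gamma)t^*=s_{\gamma'}^{\pm1}\quad\text{in }\bar B\tag{6.1}$$
for every cyclic component, and likewise for $\psi$.

**The composites.** Let $h$ be filtered with $g_0f_0-1=dh$ and $g_1f_1-1=hd$. By Lemma 4.2, choose unitaries $y_v:p_{g_0f_0v}\to p_v$ of index $hv$. Put
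$$\eta_v=y_v\,\xi'_{f_0v}\,\psi(\xi_v):\psi\varphi(p_v)\to p_v,\qquad \rho(s_e)=\eta_{s(e)}\,\psi\varphi(s_e)\,\eta_{r(e)}^*.$$
This defines an endomorphism $\rho$ of $A$ fixing every $p_v$. Each finite sum of the $\eta_v$ is a partial isometry in the stable algebra $A$, so it extends to a unitary in the unitization. Hence $\rho$ is approximately unitarily equivalent to $\psi\varphi$.

By (I1) and Lemma 4.3,
$$\operatorname{ind}\rho(c_v)=hMv+g_1f_1v-hv=g_1f_1v-hdv=v.$$
So the unitary $u_v=\rho(c_v)^*c_v$ of $p_vAp_v$ has index zero. By (I4) and Lemma 4.1, it lies in $U_0(p_vAp_v)$. Moreover, $\rho(s_e)=u_{s(e)}s_e$.

Consider a cyclic component. By (6.1) for $\varphi$ and $\psi$, the image of $\rho(s_\gamma)$ in $p_vAp_v/J_v$ is unitarily conjugate to $s_\gamma^{\pm1}$. That algebra is commutative, so the image equals $s_\gamma^{\pm1}$. The sign is positive, since deforming the $u_w$ to $p_w$ deforms $\rho(s_\gamma)$ to $s_\gamma$.

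Theorem 5.1 now shows that $\psi\varphi$ is approximately unitarily equivalent to $\mathrm{id}_A$. By symmetry, $\varphi\psi$ is approximately unitarily equivalent to $\mathrm{id}_B$. Elliott's intertwining argument [R2, Corollary 2.3.4] gives an isomorphism $A\to B$ approximately unitarily equivalent to $\varphi$. This isomorphism induces $\alpha$. ∎

## 7. Proofs of Theorem B and Corollary C

**Lemma 7.1.** *Let $\varphi:A\to B$ be a homotopy equivalence of C\*-algebras with given increasing sequential approximate units of projections. Then $\varphi_*$ carries the scale of $A$ to that of $B$. In particular, taking $\varphi=\mathrm{id}$, the scale does not depend on the approximate unit.*

*Proof.* Let $\psi$ be a homotopy inverse. Suppose $e\in A$ and $f\in B$ belong to the approximate units, and $\tilde e\le f$ is a projection homotopic to $\varphi(e)$. Then $\psi(\tilde e)$ is homotopic to $e$. So a unitary connected to $1$ conjugates the pair $\psi(\tilde e)\le\psi(f)$ to a pair $e\le\tilde f$.

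After a small perturbation of $\tilde f-e$ inside $(1-e)A(1-e)$, we have $\tilde f\le e'$ for a later member $e'$ of the approximate unit. The projection $\tilde f$ is homotopic to $\psi(f)$, and $[\tilde f-e]=\psi_*[f-\tilde e]$.

Now exchange the roles of $A$ and $B$, and repeat. Starting from $e=\tilde e=0$, we obtain chains
$$0=e\le\tilde f\le e'\le\tilde f'\le\cdots,\qquad 0=\tilde e\le f\le\tilde e'\le f'\le\cdots$$
whose increments correspond under $\varphi_*=\psi_*^{-1}$. Each chain shares a cofinal subsequence with the given approximate unit, so it represents the same scale. ∎

**Proof of Theorem B.** Necessity follows from Lemma 7.1. Conversely, suppose $\alpha$ preserves the scale. Lift it to $\Phi:A\otimes\mathbb K\to B\otimes\mathbb K$ by Theorem A, and regard $A$ and $B$ as corners of their stabilizations.

A sequence $([r_n])$ in $V(B)$ determines the Hilbert module $\bigoplus_n r_n(B\otimes\mathbb K)$. Summing consecutive terms does not change its isomorphism class. The hypothesis therefore gives a unitary of Hilbert modules
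$$T:\overline{\Phi(A)(B\otimes\mathbb K)}\to\overline{B(B\otimes\mathbb K)}.$$
The algebras of compact operators on these modules are $\Phi(A)$ and $B$. So $\operatorname{Ad}T\circ\Phi$ is an isomorphism $A\to B$. On $e_nAe_n$ it differs from $\Phi$ by conjugation with the partial isometry $T(\Phi(e_n))\in B\otimes\mathbb K$. Hence it also induces $\alpha$. ∎

**Proof of Corollary C(1).** An isomorphism of ordered filtered K-theory restricts to an isomorphism of $\mathrm{FK}_R^+$. Apply Theorem A. ∎

**Proof of Corollary C(2).** A homotopy equivalence induces an isomorphism of the monoids $V$, and hence of the lattices $\mathcal L$. An endomorphism homotopic to the identity acts trivially on $V$, so it preserves every ideal in $\mathcal L$. The equivalence therefore induces homotopy equivalences of all corresponding ideals and subquotients. So it induces an isomorphism of $\mathrm{FK}_R^+$. Apply Lemma 7.1 and Theorem B. ∎

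**Proof of Corollary C(3).** The passage from algebraic to topological filtered K-theory is due to [RT, ERRS2]. We give the short argument needed here.

For a ring $L$ with local units, consider the ideals $I$ such that $M_\infty(I)$ is generated by idempotents. Form the data (1)–(3) of Section 1 using algebraic K-theory. These data are Morita invariant. We claim that for $L=L_{\mathbb C}(E)$, dividing each $K_1$-group by its maximal divisible subgroup gives $\mathrm{FK}_R^+(C^*(E))$, compatibly with the natural map $V(L)\to V(C^*(E))$.

Desingularization embeds $L_{\mathbb C}(E)$ and $C^*(E)$ as full corners by the same formulas [AA, DT]. So we may assume that $E$ is regular. By [AMP], $V(L)\to V(C^*(E))$ is an isomorphism. This identifies the lattices and the ordered $K_0$-groups. Write $L_H$ for the ideal corresponding to $H$. If an irreducible $H$ is not of the form $H_C$, then $L_H/L_{H^-}$ is ultramatricial, and its $K_1$ is divisible.

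For a component $C$, the algebra $L_{\mathbb C}(C)$ is a full corner of $L_{H_C}/L_{H_C^-}$. Consider the algebraic Toeplitz extension
$$0\to\bigoplus_{v\in C}M_\infty(\mathbb C)\to\mathrm{Cohn}(C)\to L_{\mathbb C}(C)\to0.$$
For a row-finite graph, $K_1$ of the complex Leavitt path algebra is $\operatorname{coker}(d\otimes\mathbb C^\times)\oplus\ker d$, where $d$ is defined on the non-sinks [ABC]. The Cohn algebra is the Leavitt path algebra of a graph whose map $d$ is injective. So its $K_1$ is divisible. Its $K_0$ is $\mathbb Z^C$, and the inclusion of the ideal induces the map $d$ of the graph $C$. The index map thus takes $K_1(L_{\mathbb C}(C))$ onto the free group $K_1(C)$, with divisible kernel.

The generators of $L$ indexed by $C$ satisfy the Cohn relations. They give a morphism from the above extension to
$$0\to L_{H_C^-}\to L_{H_C}\to L_{H_C}/L_{H_C^-}\to0.$$
It sends the gap idempotent at $v$ to the sum of the $s_es_e^*$ with $s(e)=v$ and $r(e)\notin C$. By naturality, the algebraic index map factors through $K_1(C)$ as $z\mapsto-[dz]$. A change of sign on $K_1(C)$ proves the claim.

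The Morita equivalence conjecture now follows from Theorem A.

Finally, let $\vartheta:L_{\mathbb C}(E)\to L_{\mathbb C}(F)$ be a ring isomorphism. By the claim it gives an isomorphism of the invariants of $C^*(E)$ and $C^*(F)$, which acts on $V$ as $\vartheta_*$. Let $e_n$ and $f_n$ be increasing, exhaustive finite sums of vertex projections in the two algebras. They are local units for the Leavitt path algebras. After passing to subsequences, we therefore have a chain of idempotents
$$\vartheta(e_1)\le f_1\le\vartheta(e_2)\le f_2\le\cdots.$$
Summing its increments in blocks in one way gives the image of the scale of $C^*(E)$. Summing them in the other way gives the scale of $C^*(F)$. Theorem B now gives $C^*(E)\cong C^*(F)$. ∎

## References

- [AA] G. Abrams, G. Aranda Pino, *The Leavitt path algebras of arbitrary graphs*, Houston J. Math. 34 (2008).
- [ABC] P. Ara, M. Brustenga, G. Cortiñas, *K-theory of Leavitt path algebras*, Münster J. Math. 2 (2009).
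- [AMP] P. Ara, M. A. Moreno, E. Pardo, *Nonstable K-theory for graph algebras*, Algebr. Represent. Theory 10 (2007).
- [AT] G. Abrams, M. Tomforde, *Isomorphism and Morita equivalence of graph algebras*, Trans. Amer. Math. Soc. 363 (2011).
- [Be] I. D. Berg, *On approximation of normal operators by weighted shifts*, Michigan Math. J. 21 (1974).
- [BH] M. Boyle, D. Huang, *Poset block equivalence of integral matrices*, Trans. Amer. Math. Soc. 355 (2003).
- [BM] R. Bentmann, R. Meyer, *A more general method to classify up to equivariant KK-equivalence*, Doc. Math. 22 (2017).
- [BPRS] T. Bates, D. Pask, I. Raeburn, W. Szymański, *The C\*-algebras of row-finite graphs*, New York J. Math. 6 (2000).
- [CET] T. M. Carlsen, S. Eilers, M. Tomforde, *Index maps in the K-theory of graph algebras*, J. K-Theory 9 (2012).
- [Cu] J. Cuntz, *K-theory for certain C\*-algebras*, Ann. of Math. 113 (1981).
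- [DT] D. Drinen, M. Tomforde, *The C\*-algebras of arbitrary graphs*, Rocky Mountain J. Math. 35 (2005).
- [ERR] S. Eilers, G. Restorff, E. Ruiz, *Classification of graph C\*-algebras with no more than four primitive ideals*, in Operator Algebra and Dynamics, Springer (2013); arXiv:1212.6750.
- [ERRS1] S. Eilers, G. Restorff, E. Ruiz, A. P. W. Sørensen, *The complete classification of unital graph C\*-algebras: geometric and strong*, Duke Math. J. 170 (2021).
- [ERRS2] S. Eilers, G. Restorff, E. Ruiz, A. P. W. Sørensen, *Filtered K-theory for graph algebras*, arXiv:1610.02232.
- [ET] S. Eilers, M. Tomforde, *On the classification of nonsimple graph C\*-algebras*, Math. Ann. 346 (2010).
- [Ho] C. Holton, *The Rohlin property for shifts of finite type*, J. Funct. Anal. 229 (2005); arXiv:math/0411394.
- [KMST] T. Katsura, P. S. Muhly, A. Sims, M. Tomforde, *Graph algebras, Exel–Laca algebras, and ultragraph algebras coincide up to Morita equivalence*, J. Reine Angew. Math. 640 (2010).
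- [Ph] N. C. Phillips, *Approximation by unitaries with finite spectrum in purely infinite C\*-algebras*, J. Funct. Anal. 120 (1994).
- [Pi] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).
- [R1] M. Rørdam, *Classification of Cuntz–Krieger algebras*, K-Theory 9 (1995).
- [R2] M. Rørdam, *Classification of nuclear, simple C\*-algebras*, Encyclopaedia Math. Sci. 126, Springer (2002).
- [Re] G. Restorff, *Classification of Cuntz–Krieger algebras up to stable isomorphism*, J. Reine Angew. Math. 598 (2006).
- [Ri] M. A. Rieffel, *The homotopy groups of the unitary groups of non-commutative tori*, J. Operator Theory 17 (1987).
- [RT] E. Ruiz, M. Tomforde, *Ideal-related K-theory for Leavitt path algebras and graph C\*-algebras*, Indiana Univ. Math. J. 62 (2013).
- [T1] M. Tomforde, *A unified approach to Exel–Laca algebras and C\*-algebras associated to graphs*, J. Operator Theory 50 (2003).
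- [T2] M. Tomforde, *Stability of C\*-algebras associated to graphs*, Proc. Amer. Math. Soc. 132 (2004).
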